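# The anti-holomorphic scaling limit of random almost holomorphic sections, and the probability that a random divisor is symplectic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shiffman and Zelditch proved that the joint distribution of the 1-jets of a random almost holomorphic section of $L^N$ has a universal scaling limit, in which the $\bar\partial$-directions collapse to zero. We determine the law in the collapsed directions. After magnification by $\sqrt N$, the $\bar\partial$-derivative is the Nijenhuis tensor applied to the holomorphic Hessian, up to a multiple of the section. We then answer, for one section, their question whether Donaldson's symplectic submanifolds can be produced by the probabilistic method. In real dimension $2m$, the random zero set is symplectic with probability $\exp(-(\Lambda+o(1))N^{m-2})$, with $\Lambda$ explicit. In dimension four this probability has a positive limit, and the defects of the zero set converge to a Poisson process.

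## 1. Introduction

### Setting

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2m\ge4$. Fix a compatible almost complex structure $J$, and put $g=\omega(\cdot,J\cdot)$ and $dV=\omega^m/m!$. Let $L$ be a Hermitian line bundle with a unitary connection whose curvature satisfies $\frac i2\Theta=\omega$. Let $\mathcal H_N\subset C^\infty(M,L^N)$ be one of the following spaces:

* **(BG)** the space $H^0_J(M,L^N)$ of Boutet de Monvel and Guillemin [BG], as constructed in [SZ1] and used in [SZ2];
* **(GU)** the Guillemin–Uribe space [GU], spanned by the eigensections of $\nabla^*\nabla-2mN$ in its lowest, bounded, cluster of eigenvalues.

Put $\epsilon=N^{-1/2}$. Our random section is
$$f=(\pi/N)^{m/2}\sum_i c_is_i,$$
where $(s_i)$ is an orthonormal basis of $\mathcal H_N$ and the $c_i$ are independent standard complex Gaussians. Thus $f/\|f\|_{L^2}$ is uniform on the unit sphere.

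Let $Z_1,\dots,Z_m$ be a local frame of $T^{1,0}M$ with $g(Z_j,\bar Z_k)=\frac12\delta_{jk}$. Write
$$D_jf=\epsilon\nabla_{Z_j}f,\qquad \bar D_jf=\epsilon\nabla_{\bar Z_j}f,\qquad (D^2f)_{kl}=\epsilon^2\,\nabla^2f(Z_k,Z_l),$$
using the Levi-Civita connection. The matrix $D^2f$ is symmetric, because $\Theta$ has type $(1,1)$.

The *scaled chart* at $x$ uses normal coordinates $z=\epsilon u$, with $\partial/\partial z_j=Z_j$ at $x$, and trivializes $L$ unitarily by radial parallel transport. In this chart we obtain the $Z_j$ by projecting the $\partial/\partial z_j$ to $T^{1,0}M$ and applying Gram–Schmidt. The operators $D_j,\bar D_j$ then have coefficients smooth in $(\epsilon,u)$. At $\epsilon=0$ they equal
$$\mathcal D_j=\partial_{u_j}-\tfrac12\bar u_j,\qquad \bar{\mathcal D}_j=\partial_{\bar u_j}+\tfrac12u_j .$$

The Bargmann–Fock field $F$ is the complex Gaussian field on $\mathbb C^m$ with covariance
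$$K(u,v)=e^{u\cdot\bar v-(|u|^2+|v|^2)/2}.$$
It satisfies $\bar{\mathcal D}_jF=0$. At each point, the variables $\mathcal D^\gamma F/\sqrt{\gamma!}$ are independent standard complex Gaussians.

### Previous results

The main theorem of [SZ2] concerns the law $\mathbf D^N$ of the values and scaled coordinate covariant derivatives of $f/\|f\|$ at $n$ fixed points of a scaled chart. It states that $\mathbf D^N$ converges weakly to the law $\mathbf D^\infty$ of $\operatorname{Vol}(M)^{-1/2}(F,\mathcal DF,0)$ at those points. This extends the holomorphic case [BSZ].

The kernel expansions of [SZ1], Ma–Marinescu [MM], Charles [Ch] and Kordyukov [Ko] readily give convergence of all jets of $f$, with upper bounds on the rate. I regard these consequences as known. The size of $\bar\partial f$ is also known: [SZ3] gives an almost sure bound $O(\sqrt{\log N})$, and the spectral density function of [GU, MM] gives its mean square in case (GU). The Nijenhuis tensor appears in the symbol construction of [SZ1, §2] and in the coefficients computed in [MM].

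Donaldson [Do] constructed sections with $|\bar\partial s|<|\partial s|$ along $s^{-1}(0)$, which makes $s^{-1}(0)$ symplectic. His deterministic argument was simplified in [Au] and adapted to $H^0_J$ in [SZ1]. Shiffman and Zelditch [SZ2, §1] asked for a probabilistic proof. They stated a failure probability $O(N^{-1+\eta})$, for every $\eta>0$, on one ball of radius $O(N^{-1/2})$, and noted that it cannot be summed over $M$. I know of no earlier asymptotics for the global probability. For integrable $J$, related results are the transversality estimates of [AG] and the Poisson limit for close zeros on curves in [FY].

### New results

Define the components of the Nijenhuis tensor by $[\bar Z_j,\bar Z_k]^{1,0}=\sum_l\nu_{jkl}Z_l$. For a symmetric matrix $H$, put
$$T_{jkl}=\tfrac16(\nu_{jkl}+\nu_{jlk}),\qquad (T\cdot H)_j=\sum_{k,l}T_{jkl}H_{kl}.$$

**Theorem 1.** There is a Lipschitz $(0,1)$-form $\alpha$, which is zero in case (GU), such that the following hold.

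1. Uniformly on $M$,
$$\mathbb E\,\big|\bar Df-\epsilon\,(T\cdot D^2f+\alpha f)\big|^2=O(\epsilon^4).$$
2. In the scaled chart at $x$, the pair $(f,\epsilon^{-1}\bar Df)$ converges in law in $C^\infty_{\rm loc}(\mathbb C^m)$ to $(F,G)$, where
$$G=T_x\cdot\mathcal D^2F+\alpha_xF.$$
3. At $n$ fixed distinct points of this chart, the joint law of $(f,Df,\epsilon^{-1}\bar Df)$ is within $O(\epsilon)$ of that of $(F,\mathcal DF,G)$ in the Wasserstein distance $W_2$. Suppose that $H\mapsto T_x\cdot H$ is onto; for $m=2$ this just means $\nu(x)\ne0$. Then the limit is nondegenerate on all 1-jets, and the bound also holds in total variation. Both statements also hold for $\operatorname{Vol}(M)^{1/2}f/\|f\|$.
4. At distinct points, $W_2(\mathbf D^N,\mathbf D^\infty)=O(N^{-1/2})$. This is the exact order if $\nu(x)\ne0$.

The second theorem is global. For $a\ge1$, define the *defect set*
$$\mathcal B_a=\{x\in M:\ f(x)=0,\ |Df(x)|\le a|\bar Df(x)|\}.$$
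Donaldson's condition is $\mathcal B_1=\emptyset$. For $H$ symmetric and invertible and $b\in\mathbb C^m$, put
$$\Phi(w)=\tfrac12w^{\mathsf T}Hw+b\cdot\bar w,\qquad \Omega_a(H,b)=\{\Phi(w):|Hw|\le a|b|\}\subset\mathbb C .$$
Let $H$ be distributed as $\mathcal D^2F(0)$. Its entries $H_{jk}$, $j\le k$, are independent complex Gaussians of variance $1+\delta_{jk}$. Define
$$\lambda_a(x)=\pi^{-m-1}\,\mathbb E\big[\,|\det H|^2\operatorname{Area}\Omega_a(H,T_x\cdot H)\big],\qquad \Lambda_a=\int_M\lambda_a\,dV .$$

**Theorem 2.** The constant $\Lambda_a$ is finite, and it is positive exactly when $J$ is not integrable. As $N\to\infty$,
$$\log\mathbb P(\mathcal B_a=\emptyset)=-(\Lambda_a+o(1))N^{m-2},$$
$$\log\mathbb P\big(f^{-1}(0)\text{ is a symplectic submanifold}\big)=-(\Lambda_1+o(1))N^{m-2}.$$
If $m=2$, then $\lambda_a=c_a|\nu|^4$, where $|\nu|^2=|\nu_{121}|^2+|\nu_{122}|^2$ and
$$c_a=\frac1{81\pi^3}\,\mathbb E\big[\,|\det H|^2\operatorname{Area}\Omega_a\big(H,(H_{12},-H_{11})\big)\big]>0 .$$
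In that case $\mathcal B_a$ converges in law, as a random compact set, to a Poisson point set of intensity $c_a|\nu|^4dV$.

Compact sets carry the Hausdorff topology, with $\emptyset$ isolated.

On a four-manifold, then, a random zero set is symplectic with limiting probability $\exp(-c_1\int_M|\nu|^4dV)>0$. In higher dimensions with $J$ non-integrable, the probability tends to zero but is positive for all large $N$. The proof uses neither Donaldson's iteration nor a quantitative Sard theorem. It does not give his stronger uniform lower bound on $|Df|$ along the zero set.

## 2. The input on the kernels

From now on, distances $d$, balls and pointwise norms of derivatives refer to the metric $Ng$, whose volume form is $dV_N=N^mdV$. Let $\Pi_N$ be the orthogonal projector onto $\mathcal H_N$. The covariance of $f$ is $K_N=(\pi/N)^m\Pi_N$. We use only the following three properties.

**(K1)** In the scaled chart at $x$,
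$$K_N(u,v)=K(u,v)\Big(1+\sum_{r=1}^3\epsilon^r\beta_r(u,v)\Big)+O(\epsilon^4)$$
in $C^\infty_{\rm loc}$, uniformly in $x$ and the frame. Each $\beta_r$ is a polynomial in $u,\bar u,v,\bar v$ with the parity of $r$, and $\deg\beta_1\le3$.

**(K2)** For every $k$,
$$|K_N(x,y)|+\epsilon^{-1}|\bar D_xK_N(x,y)|\le C_k(1+d(x,y))^{-k}.$$

**(K3)** Let $\Box=\bar\partial^*\bar\partial$ be formed with the original metric $g$. There are a smooth complex vector field $V$ and a smooth function $\phi$ such that
$$\|(\Box-\nabla_V-N\phi)s\|_{L^2}\le C\|s\|_{L^2}\qquad(s\in\mathcal H_N).$$

The uniformity in (K1) shows that the $\beta_r$ depend continuously on $x$ and the frame. By (K1) and Cauchy–Schwarz, all covariant derivatives of $K_N$ are uniformly bounded. Interpolating with (K2) on unit balls gives
$$|\nabla_x^i\nabla_y^jK_N(x,y)|\le C_{ijk}(1+d(x,y))^{-k}.\tag{1}$$

*Case (GU).* Theorem 1 of [Ko] gives (K1), with the remainder bounded by a polynomial times $e^{-c|u-v|}$, up to $O(N^{-\infty})$. Away from the diagonal the kernel is $O(N^{-\infty})$ [MM]. Taking $u=0$, where $\partial_{\bar u}K=0$, gives (K2). The identity $\nabla^*\nabla-2mN=2\Box$ gives (K3) with $V=0$ and $\phi=0$.

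*Case (BG).* Property (K1) is [SZ1, Theorem 3.1]. Property (K2) is the decay of the peak sections and their $\bar\partial$-derivatives [SZ1, §5]. It can also be read from the parametrix. By stationary phase, $K_N$ is $e^{iN\varphi}$ times a symbol of order zero, modulo $O(N^{-\infty})$. Here $N\operatorname{Im}\varphi\ge cd^2$, and $\bar\partial_b\varphi$ vanishes to second order on the diagonal. So the left side of (K2) is $O((1+d^2)e^{-cd^2})+O(N^{-\infty})$.

To check (K3), work on the circle bundle. Put $\Pi=\bigoplus\Pi_N$, and let $\Sigma$ be the cone spanned by the connection form. The projector $\Pi$ is microlocally smoothing away from $\Sigma$. By construction [SZ1, §2], it is annihilated by a first-order pseudodifferential system whose principal symbols generate an ideal containing the principal symbol of $\Box_b$. Hence $\Box_b\Pi=B\Pi$ modulo smoothing operators, with $B$ classical of order one.

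Let $X_j$ be the horizontal lifts of finitely many vector fields spanning $TM$. Taylor expansion of the symbol of $B$ at $\Sigma$ gives, microlocally near $\Sigma$,
$$B=\tilde V+\sum C_{jk}X_jX_k+C_0,$$
where $\tilde V$ is a vector field, the $C_{jk}$ have order $-1$, and $C_0$ has order $0$. By (1) and Schur's test, $\|X_jX_k\Pi_N\|=O(N)$. An operator of order $-1$ has norm $O(1/N)$ on functions of weight $N$. So $\|(\Box_b-\tilde V)\Pi_N\|=O(1)$. Averaging over the circle action makes $\tilde V$ invariant, which gives (K3).

Property (K3) is used only in Step 4 below. For any family of spaces satisfying (K1) and (K2), the same proofs work with $T$ replaced by $T+S$, for some totally symmetric tensor $S$. Only the explicit simplifications for $m=2$ are lost.

## 3. Proof of Theorem 1

For any linear functional $\ell$ on $\mathcal H_N$, orthonormality of the $s_i$ gives
$$\mathbb E|\ell f|^2=\pi^{-m}\int_M\big|\mathbb E[\ell f\,\overline{f(y)}]\big|^2dV_N(y).\tag{2}$$

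**Step 1: size of $\bar Df$.** By (2) and (K2), $\mathbb E|\bar Df|^2=O(\epsilon^2)$ uniformly. By (K1), the covariance kernel of $\bar Df$ in a scaled chart has the form $k_0+\epsilon k_1+O(\epsilon^2)$ in $C^\infty_{\rm loc}$. Cauchy–Schwarz forces $k_0=k_1=0$. Thus, for every $k$,
$$\mathbb E|\nabla^kf|^2=O(1),\qquad \mathbb E|\nabla^k\bar Df|^2=O(\epsilon^2).\tag{3}$$

**Step 2: a relation between the jets.** At the centre of the chart, $\bar D_j=\partial_{\bar u_j}$ and $(D^2f)_{kl}=\partial_{u_k}\partial_{u_l}f$. By (K1),
$$\epsilon^{-1}\mathbb E[\bar D_jf(0)\overline{f(v)}]\longrightarrow q_j(v)e^{-|v|^2/2}\quad\text{in }C^\infty_{\rm loc},$$
where $q_j=\partial_{\bar u_j}\beta_1(0,\cdot)$ is an even polynomial of degree at most two.

By (3), $\epsilon^{-1}\mathbb E[\bar D_jf(0)\overline{\bar D_kf(v)}]\to0$. Therefore
$$(\partial_{v_k}+\tfrac12\bar v_k)\big(q_je^{-|v|^2/2}\big)=0,$$
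which says $\partial_{v_k}q_j=0$. We can thus write
$$q_j=\sum_{k,l}\tau_{jkl}\bar v_k\bar v_l+\alpha_j,\qquad \tau_{jkl}=\tau_{jlk},$$
with coefficients continuous in $x$ and the frame.

Put $\ell f=\bar D_jf(0)-\epsilon(\tau\cdot D^2f+\alpha f)_j(0)$. Since $\partial_{u_k}\partial_{u_l}K(0,v)=\bar v_k\bar v_le^{-|v|^2/2}$, the function $\epsilon^{-1}\mathbb E[\ell f\,\overline{f(v)}]$ tends to zero locally uniformly. By (K2) and (1) it decays rapidly, uniformly in $N$. So (2) gives $\mathbb E|\ell f|^2=o(\epsilon^2)$.

The functional $\ell$ is a derivative of odd order plus $\epsilon$ times derivatives of even order. The parity in (K1) therefore gives
$$\mathbb E|\ell f|^2=v_0(x)+v_2(x)\epsilon^2+O(\epsilon^4)$$
uniformly. Hence $v_0=v_2=0$, and
$$\mathbb E\,|\bar Df-\epsilon(\tau\cdot D^2f+\alpha f)|^2=O(\epsilon^4).\tag{4}$$
The limiting law of $(f,D^2f)$ is nondegenerate, so (4) determines $\tau$ and $\alpha$. They are therefore tensors.

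**Step 3: regularity and convergence.** By (4), uniformly in $y$,
$$\mathbb E[\bar D_jf\,\overline{(D^2f)_{kl}}](y)=2\epsilon\tau_{jkl}(y)+O(\epsilon^2).$$
If $y$ has coordinate $u$ in the scaled chart at $x$, with $|u|\le1$, then (K1) expresses the left side as $e_0(u)+\epsilon e_1(u)+O(\epsilon^2)$. Letting $N\to\infty$ and using continuity of $\tau$, we get $e_0=0$ and $e_1=2\tau_{jkl}(x)$. So $\tau(y)-\tau(x)=O(\epsilon)$ whenever the $g$-distance from $x$ to $y$ is at most $\epsilon$. This holds for all large $N$, so $\tau$ is Lipschitz. The same argument with $\mathbb E[\bar D_jf\,\bar f]$ applies to $\alpha$.

By (3) and Sobolev embedding, $(f,\epsilon^{-1}\bar Df)$ is tight in $C^\infty_{\rm loc}$. By (K1) and (4), its limit is $(F,G)$ with $G=\tau_x\cdot\mathcal D^2F+\alpha_xF$.

**Step 4: $\tau=T$.** Since $\Theta(\bar Z_j,\bar Z_k)=0$,
$$[\bar D_j,\bar D_k]f=\epsilon\sum_l\nu_{jkl}D_lf+O(\epsilon|\bar Df|).$$
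Divide by $\epsilon$ and pass to the limit:
$$\bar{\mathcal D}_jG_k-\bar{\mathcal D}_kG_j=\sum_l\nu_{jkl}\mathcal D_lF.$$
From $[\bar{\mathcal D}_j,\mathcal D_k]=-\delta_{jk}$ we get $\bar{\mathcal D}_jG_k=-2\sum_l\tau_{kjl}\mathcal D_lF$. Hence
$$2(\tau_{jkl}-\tau_{kjl})=\nu_{jkl}.\tag{5}$$
If $S$ is the total symmetrization of $\tau$, it follows that
$$\tau_{jkl}-S_{jkl}=\tfrac13(\tau_{jkl}-\tau_{kjl})+\tfrac13(\tau_{jlk}-\tau_{ljk})=T_{jkl}.$$

By (K3), $\int_M\mathbb E|(\Box-\nabla_V-N\phi)f|^2dV=O(1)$. Locally
$$\Box=-2\sum_j(\nabla_{Z_j}+\operatorname{div}Z_j)\nabla_{\bar Z_j}.$$
So by (3), $\Box f$ and $\nabla_Vf$ have variance $O(N)$, which forces $\phi=0$. Multiply the integral bound by $\epsilon^2$ and apply Fatou's lemma. For almost every $x$,
$$2\sum_j\mathcal D_jG_j+\sum_jV_j\mathcal D_jF=0,$$
where $V^{1,0}=\sum V_jZ_j$. The third-order term is $2\sum S_{jkl}\mathcal D_j\mathcal D_k\mathcal D_lF$, and the remaining terms have order one. By independence and continuity, $S=0$ and $\alpha_j=-V_j/2$ everywhere. This proves parts 1 and 2.

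When $m=2$, an $SU(2)$ change of frame arranges $[\bar Z_1,\bar Z_2]^{1,0}=|\nu|Z_1$ at $x$. Then
$$T_x\cdot H=\tfrac13|\nu|\,(H_{12},-H_{11}),\tag{6}$$
which is onto if $\nu(x)\neq0$.

**Step 5: rates.** At $n$ distinct points, $(F,\mathcal DF,\mathcal D^2F)$ is nondegenerate, because polynomials interpolate arbitrary holomorphic 2-jets. Its covariance differs from that of $(f,Df,D^2f)$ by $O(\epsilon)$. Coupling through square roots of the covariances gives $W_2$-distance $O(\epsilon)$.

By part 1 and the Lipschitz bound, $(f,Df,\epsilon^{-1}\bar Df)$ is a fixed linear image of $(f,Df,D^2f)$, up to $O(\epsilon)$ in $L^2$. This gives the $W_2$ bound in part 3, and shows that the covariances differ by $O(\epsilon)$. If $T_x$ is onto, the limiting Gaussian is nondegenerate, so the total variation distance is also $O(\epsilon)$.

For the spherical model write $f=\varrho\hat f$, where $\hat f=\operatorname{Vol}(M)^{1/2}f/\|f\|$ and $\varrho$ is independent of $\hat f$. By (K1),
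$$\dim\mathcal H_N=(N/\pi)^m\operatorname{Vol}(M)(1+O(\epsilon^2)).$$
Thus $\mathbb E|\varrho-1|^2=O(\epsilon^2)$, which transfers the $W_2$ bound. The total variation bound transfers by [DF]: a fixed number of coordinates of a uniform point on the sphere of radius $\sqrt k$ in $\mathbb R^k$ is within $O(1/k)$ of a standard Gaussian in total variation.

Finally, the coordinate derivatives defining $\mathbf D^N$ differ from $D,\bar D$ by linear combinations of $D,\bar D$ with coefficients $O(\epsilon)$. This gives the upper bound in part 4. At one point, the anti-holomorphic coordinate derivative of $f$ equals
$$\epsilon\big(T_x\cdot D^2f+\text{a bounded linear function of }(f,Df)\big)+O_{L^2}(\epsilon^2).$$
Its mean square is at least $\epsilon^2(\mathbb E|T_x\cdot H|^2+o(1))$, and this coordinate vanishes under $\mathbf D^\infty$. By (5), $T_x\ne0$ if $\nu(x)\ne0$. The lower bound follows. ∎

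## 4. The local structure of defects

We will show that, apart from negligible events, defects occur near critical points where $|f|$ is of order $\epsilon^2$. Near such a point Theorem 1 reduces $f$ to the quadratic model $\Phi$.

Fix $a\ge1$ and put
$$R=\epsilon^{-\delta},\qquad\kappa=5m+4,\qquad r=R^{-\kappa-2}.$$
We write $O^*(X)$ for a quantity bounded by $CR^{C'}X$, where $C'$ depends only on $m$. Finitely many exponents $C'$ occur. We choose $\delta>0$ so small that each corresponding power of $R$ is at most $\epsilon^{-1/10}$. Throughout, $N$ is large. The least singular value of a matrix $H$ is denoted $\sigma(H)$.

### A field with finite range of dependence

Let $W$ be $L^N$-valued complex white noise for $dV_N$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We realize $f$, and define $h$, by
$$f(x)=\pi^{-m/2}\!\int K_N(x,y)\,dW(y),\qquad h(x)=\pi^{-m/2}\!\int\chi\Big(\frac{d(x,y)}R\Big)K_N(x,y)\,dW(y).$$
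This truncation is a standard device in Gaussian percolation; see for example [MV].

By (1), every derivative of $f-h$ has variance $O(\epsilon^\infty)$. So (3) and Theorem 1(1) hold for $h$. At each point, $(h,Dh,D^2h)$ has a density $\psi_N(s,\xi,H)\le Ce^{-c|H|^2}$, which converges locally uniformly to the density of $(F,\mathcal DF,\mathcal D^2F)(0)$.

Choose a maximal $1$-separated set $\{x_i\}$ and a Borel partition of $M$ into cells $Q_i\subset \bar B(x_i,1)$. There are $O(N^m)$ cells. Let $\mathcal A$ be the event that $|f-h|+|\nabla(f-h)|\le\epsilon^3$ on $M$. Let $\mathcal G_i$ be the event that, on $B(x_i,3)$,
$$|\nabla^kh|\le R\ \ (k\le3),\qquad|\nabla^k\bar Dh|\le\epsilon R\ \ (k\le1),\qquad|\epsilon^{-1}\bar Dh-T\cdot D^2h-\alpha h|\le\epsilon R^2 .$$

**Lemma 3.** We have $\mathbb P(\mathcal A^c)\le e^{-N^m}$ and $\mathbb P(\mathcal G_i^c)=O(\epsilon^\infty)$. The second bound also holds conditionally on $Dh(p)=0$, uniformly in $i$ and $p$.

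*Proof.* Suppose that a centred Gaussian field on a ball of fixed radius has derivatives of variance at most $s^2$, up to order $k+m+1$. By Sobolev embedding and Gaussian concentration, its $C^k$ norm exceeds $ts$ with probability at most $Ce^{-ct^2}$.

Apply this to $f-h$, with $s=O(\epsilon^\infty)$, and sum over the cells. This bounds $\mathbb P(\mathcal A^c)$. Applying it to $h$ and $\epsilon^{-1}\bar Dh$ handles the first two conditions in $\mathcal G_i$.

The expression in the third condition has variance $O(\epsilon^2)$ at each point. Outside an event of probability $O(\epsilon^\infty)$, it is at most $\epsilon R$ on an $\epsilon$-net of the ball. Under the first two conditions it is $CR$-Lipschitz, so the third condition follows.

Conditioning on $Dh(p)=0$ leaves the field centred Gaussian and does not increase any variance. The same proof therefore applies. ∎

### The quadratic model

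Assume $\mathcal G_i$. Let $p\in B(x_i,2)$ satisfy $|h(p)|\le\epsilon$, and put $H=D^2h(p)$. All components of $\nabla^2h(p)$ other than $H$ are $O(\epsilon R)$. Indeed, $\nabla\bar Dh=O(\epsilon R)$, the scaled derivative of $J$ is $O(\epsilon)$, and commuting two derivatives costs $O(|h(p)|)$. Taylor's formula along radial geodesics gives, in the scaled chart at $p$ and for $|u|\le1$,
$$\begin{aligned}h(u)&=h(0)+Dh(0)\cdot u+\bar Dh(0)\cdot\bar u+\tfrac12u^{\mathsf T}Hu+O\big(R|u|^2(\epsilon+|u|)\big),\\ Dh(u)&=Dh(0)+Hu+O\big(R|u|(\epsilon+|u|)\big),\\ \bar Dh(u)&=\bar Dh(0)+O(\epsilon R|u|).\end{aligned}\tag{7}$$

Suppose in addition that $\mathcal A$ holds, that $Dh(p)=0$, and that $h(p)=-\epsilon^2t$ with $t=O^*(1)$. Put $b=T_p\cdot H$. Then $\bar Dh(p)=\epsilon b+O^*(\epsilon^2)$. For $w=O^*(1)$ we obtain
$$\begin{aligned}\epsilon^{-2}f(\epsilon w)&=\Phi(w)-t+O^*(\epsilon),\\ \epsilon^{-1}Df(\epsilon w)&=Hw+O^*(\epsilon),\\ \epsilon^{-1}\bar Df(\epsilon w)&=b+O^*(\epsilon).\end{aligned}\tag{8}$$

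Let $\Omega^+(H,b)$ be the closed $1/R$-neighbourhood of $\Omega_a(H,b)$, and put
$$\Omega^-(H,b)=\Big\{\Phi(w):\ |Hw|\le a|b|-\tfrac1R,\ \ \big||Hw|-|b|\big|\ge\tfrac1R\Big\}.$$
Let $\mathcal P^\pm$ be the set of $p\in M$ such that, with $H=D^2h(p)$,
$$Dh(p)=0,\qquad\sigma(H)\ge\tfrac12R^{-\kappa},\qquad-\epsilon^{-2}h(p)\in\Omega^\pm(H,T_p\cdot H).$$
These conditions do not depend on the frames, and $\mathcal P^-\subset\mathcal P^+$. Directly from the definition of $\Phi$,
$$t\in\Omega^+(H,T_p\cdot H)\ \Longrightarrow\ |t|\le C\big(1+|H|^2/\sigma(H)\big).\tag{9}$$

Let $\mathcal X_i$ be the exceptional event that either $\mathcal G_i$ fails, or some $x\in \bar B(x_i,1)$ satisfies
$$|h(x)|\le\epsilon^2,\qquad|Dh(x)|\le\epsilon R^2,\qquad\sigma(D^2h(x))\le R^{-\kappa}.\tag{10}$$

**Lemma 4.** Assume $\mathcal G_i$.

1. If $p\in\mathcal P^+\cap Q_i$, then $h(p)=O^*(\epsilon^2)$, and $|Dh(y)|\ge\frac14R^{-\kappa}d(p,y)$ whenever $d(p,y)\le r$.
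2. On $\mathcal A\setminus\mathcal X_i$, every point of $\mathcal B_a\cap Q_i$ is within $O^*(\epsilon)$ of a point of $\mathcal P^+$.
3. On $\mathcal A$, every $p\in\mathcal P^-\cap Q_i$ is within $O^*(\epsilon)$ of a zero of $f$ at which $|Df|<a|\bar Df|$.
4. Let $a=1$ and let $f$ vanish transversally. On $\mathcal A$, if $\mathcal P^-\cap Q_i\ne\emptyset$, then $f^{-1}(0)$ is not symplectic.

*Proof.* Part 1 follows from (9) and the second line of (7).

For part 2, let $x\in\mathcal B_a\cap Q_i$. The first two inequalities of (10) hold at $x$, so $H_x=D^2h(x)$ satisfies $\sigma(H_x)>R^{-\kappa}$. By (7) at $x$, the map $u\mapsto u-H_x^{-1}Dh(u)$ preserves the closed ball of radius $2\epsilon R^{\kappa+2}$. Brouwer's theorem gives a point $p$ in this ball with $Dh(p)=0$. There $h(p)=O^*(\epsilon^2)$ and $\sigma(D^2h(p))\ge\frac12R^{-\kappa}$.

Now apply (8) at $p$, writing the coordinate of $x$ as $\epsilon w$. It gives
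$$t=\Phi(w)+O^*(\epsilon),\qquad |Hw|\le a|b|+O^*(\epsilon).$$
So $w$ is within $O^*(\epsilon)$ of the set $\{|Hw|\le a|b|\}$, and $t$ is within $O^*(\epsilon)$ of $\Omega_a(H,b)$. Hence $p\in\mathcal P^+$.

For part 3, write $t=\Phi(w_0)$, with $w_0$ as in the definition of $\Omega^-$. The differential $d\Phi_{w_0}(v)=Hw_0\cdot v+b\cdot\bar v$ has a real-linear right inverse $\Gamma$ with
$$\|\Gamma\|\le\big||Hw_0|-|b|\big|^{-1}\le R.$$
To see this, restrict to the complex line spanned by the longer of $\overline{Hw_0}$ and $b$. By (8),
$$\epsilon^{-2}f\big(\epsilon(w_0+\Gamma\zeta)\big)=\zeta+O^*(\epsilon)\qquad(\zeta\in\mathbb C,\ |\zeta|\le\epsilon^{1/2}).$$
This function has winding number one on the boundary circle, so it has a zero. At that zero,
$$\epsilon^{-1}\big(a|\bar Df|-|Df|\big)\ge R^{-1}-O^*(\epsilon^{1/2})>0.$$

For part 4, note that at a zero the Poisson bracket of $\operatorname{Re}f$ and $\operatorname{Im}f$ is a nonzero multiple of $|Df|^2-|\bar Df|^2$. So $f^{-1}(0)$ is symplectic exactly when $|Df|\ne|\bar Df|$ along it.

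Suppose this is the case. Then $|Df|<|\bar Df|$ on the whole component through the zero found in part 3. By part 1, $|Df|>|\bar Df|$ on $\partial B(p,r)$, so the component lies inside $B(p,r)$. It is a closed symplectic manifold of dimension $2m-2\ge2$ on which $\omega$ is exact. This contradicts Stokes' theorem. ∎

## 5. Local probabilities

**Lemma 5.** Uniformly in $i$, $\mathbb P(\mathcal X_i)=O(\epsilon^4/R)$.

*Proof.* Suppose that $\mathcal G_i$ holds and $x$ satisfies (10). Then every $y\in B(x,\epsilon)$ satisfies
$$|h(y)|\le C\epsilon^2R^2,\qquad|Dh(y)|\le C\epsilon R^2,\qquad|\det D^2h(y)|\le CR^{m-1-\kappa}.\tag{11}$$

The function $|\det H|^{-1}e^{-c|H|^2}$ is integrable over complex symmetric matrices. This follows by induction on the size: $\det H$ is affine in $H_{11}$, with the complementary minor as coefficient, and $\int_{\mathbb C}|Az+B|^{-1}e^{-c|z|^2}dz\le C/|A|$.

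By the bound on $\psi_N$, a fixed $y$ therefore satisfies (11) with probability at most
$$C(\epsilon^2R^2)^2(\epsilon R^2)^{2m}R^{m-1-\kappa}=C\epsilon^{2m+4}/R .$$
On the event under consideration, the set of such $y$ in $B(x_i,2)$ has volume at least $c\epsilon^{2m}$. Markov's inequality and Lemma 3 finish the proof. ∎

**Lemma 6.** Consider the event that $\mathcal G_i\cap\mathcal G_j$ holds and there are distinct points $p\in\mathcal P^+\cap Q_i$ and $q\in\mathcal P^+\cap Q_j$. Its probability is $O^*(\epsilon^8)$, uniformly in $i,j$, including $i=j$.

*Proof.* By Lemma 4(1), $d(p,q)\ge r$. By (7), $h=O^*(\epsilon^2)$ and $Dh=O^*(\epsilon)$ throughout $B(p,\epsilon)\cup B(q,\epsilon)$.

We claim that the joint density of $(h,Dh)(y)$ and $(h,Dh)(y')$ is $O^*(1)$ whenever $d=d(y,y')\ge r/2$. If $d\ge d_0$ for a large constant $d_0$, this follows from (1).

If $d\le d_0$, the covariance is within $O(\epsilon)$ of that of $(F,\mathcal DF)$ at $0$ and $(d,0,\dots,0)$, in a suitable frame. The latter covariance is $\mathcal J\mathcal J^*$, where $\mathcal J$ is the map from Fock space to these two 1-jets. Interpolate by polynomials
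$$p_1(u_1)+\sum_{k\ge2}u_kp_k(u_1),$$
with $p_1$ cubic and the other $p_k$ affine. This gives a right inverse of $\mathcal J$ of norm at most $Cd^{-3}$. The least eigenvalue of $\mathcal J\mathcal J^*$ is therefore at least $cd^6$, which is much larger than $\epsilon$. This proves the claim.

A fixed pair $(y,y')$ at distance at least $r/2$ thus satisfies the smallness conditions with probability $O^*(\epsilon^{8+4m})$. On the event in the lemma, such pairs fill a volume at least $c\epsilon^{4m}$ in $B(x_i,2)\times B(x_j,2)$. Apply Markov's inequality. ∎

**Lemma 7.** The function $\lambda_a$ is bounded. For each fixed Borel set $U\subset M$,
$$\mathbb E\,\#(\mathcal P^\pm\cap U)=N^{m-2}\Big(\int_U\lambda_a\,dV+o(1)\Big).$$
Uniformly in $i$,
$$\mathbb E\,\#(\mathcal P^+\cap Q_i)=O(\epsilon^4),\qquad\mathbb E\big[\#(\mathcal P^+\cap Q_i)\,\mathbf 1_{\mathcal G_i^c}\big]=O(\epsilon^\infty).$$

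*Proof.* The smooth Gaussian section $Dh$ has a nondegenerate density $\gamma_p$ at each point. The weighted Kac–Rice formula [AW, Theorems 6.2 and 6.4], extended to nonnegative measurable weights $\Psi$ by a monotone class argument, states that
$$\mathbb E\sum_{Dh(p)=0}\Psi(p,h)=\int_M\gamma_p(0)\,\mathbb E\big[\,|\operatorname{Jac}_pDh|\,\Psi(p,h)\ \big|\ Dh(p)=0\big]\,dV_N(p).$$
The last assertion of the lemma follows from this formula, Cauchy–Schwarz and Lemma 3.

At a zero of $Dh$, its differential is
$$v\mapsto Hv+O\big(|h|+|\bar Dh|+|\nabla\bar Dh|\big)|v|.$$
Condition on $(h,Dh,D^2h)(p)=(-\epsilon^2t,0,H)$. By (3) and Gaussian regression, the conditional mean of $|\operatorname{Jac}_pDh|$ is $|\det H|^2+O(\epsilon(1+|H|+|t|)^{2m})$. By (9), the intensity of $\mathcal P^\pm$ with respect to $dV_N$ is therefore $\epsilon^4\rho_N^\pm(p)$, where
$$\rho_N^\pm(p)=\int_{\sigma(H)\ge R^{-\kappa}/2}\ \int_{\Omega^\pm(H,T_p\cdot H)}|\det H|^2\,\psi_N(-\epsilon^2t,0,H)\,dt\,dH+O^*(\epsilon).$$

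Since $|\det H|/\sigma(H)\le|H|^{m-1}$, inequality (9) bounds $|\det H|^2\operatorname{Area}\Omega^+$ by a fixed polynomial in $|H|$. So $\rho_N^\pm$ and $\lambda_a$ are uniformly bounded, and dominated convergence applies.

It remains to show that $\operatorname{Area}\Omega^\pm(H,b)\to\operatorname{Area}\Omega_a(H,b)$ for fixed $b$ and invertible $H$. For $\Omega^+$ this holds because $\Omega_a$ is compact. For $\Omega^-$ we may assume $b\ne0$. Then $\Omega^-$ increases to
$$\Omega'=\Phi\big(\{|Hw|<a|b|,\ |Hw|\ne|b|\}\big).$$
By Sard's theorem, almost every $t$ is a regular value of the restrictions of $\Phi$ to the ellipsoids $|Hw|=|b|$ and $|Hw|=a|b|$. The fibre over such a $t$ crosses these ellipsoids transversally wherever it meets them. So if this $t$ lies in $\Omega_a$, it lies in $\Omega'$.

Hence $\rho_N^\pm\to\lambda_a$ pointwise and boundedly. Finally, $\epsilon^4dV_N=N^{m-2}dV$. ∎

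## 6. Proof of Theorem 2

The next lemma combines the Lovász local lemma [EL] with the conditioning argument of Boppana and Spencer [BS].

**Lemma 8.** Let finitely many events $E_i$ be indexed by the vertices of a graph whose degrees are at most $\Delta$, where $\Delta\ge1$. Suppose that two subfamilies are independent whenever their index sets are disjoint and joined by no edge. If $\mathbb P(E_i)\le p$ and $4\Delta p\le1$, then
$$\prod_i\big(1-(1+4\Delta p)\mathbb P(E_i)\big)\ \le\ \mathbb P\Big(\bigcap_iE_i^c\Big)\ \le\ \exp\Big(-\sum_i\mathbb P(E_i)+2\sum_i\sum_{j\sim i}\mathbb P(E_i\cap E_j)\Big).$$

*Proof.* Write $C_I=\bigcap_{j\in I}E_j^c$. For $i\notin I$, let $I_1$ be the set of neighbours of $i$ in $I$, and put $I_2=I\setminus I_1$. By induction on $|I|$,
$$\mathbb P(E_i\mid C_I)\le\frac{\mathbb P(E_i)}{\mathbb P(C_{I_1}\mid C_{I_2})}\le\frac{\mathbb P(E_i)}{1-2\Delta p}\le(1+4\Delta p)\mathbb P(E_i)\le2p .$$
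The second inequality uses the inductive bound $\mathbb P(E_j\mid C_{I_2})\le2p$ for $j\in I_1$. The induction also shows that every $C_I$ has positive probability.

For $j\in I_1$, removing the neighbours of $j$ from $I_2$ in the same way gives $\mathbb P(E_i\cap E_j\mid C_{I_2})\le2\,\mathbb P(E_i\cap E_j)$. Hence
$$\mathbb P(E_i\mid C_I)\ge\mathbb P(E_i\cap C_{I_1}\mid C_{I_2})\ge\mathbb P(E_i)-2\sum_{j\sim i}\mathbb P(E_i\cap E_j).$$
Insert both bounds into $\mathbb P(\bigcap_iE_i^c)=\prod_i\big(1-\mathbb P(E_i\mid C_{\{j<i\}})\big)$. ∎

Define
$$E_i^+=\mathcal X_i\cup\{\mathcal P^+\cap Q_i\ne\emptyset\},\qquad E_i^-=\mathcal G_i\cap\{\mathcal P^-\cap Q_i\ne\emptyset\}.$$
Both events depend only on the white noise in $B(x_i,R+4)$. Join distinct indices $i,j$ when $d(x_i,x_j)\le3R$. By Lemmas 5 and 7, Lemma 8 applies to each family, with $\Delta=O(R^{2m})$ and $p=O(\epsilon^4)$. In particular $\Delta p\to0$.

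**Lower bound.** Lemmas 5 and 7 give
$$\sum_i\mathbb P(E_i^+)\le(\Lambda_a+o(1))N^{m-2}.$$
If $\mathcal A$ holds and no $E_i^+$ occurs, then $\mathcal B_a=\emptyset$ by Lemma 4(2). So Lemmas 8 and 3 give
$$\mathbb P(\mathcal B_a=\emptyset)\ge\exp\big(-(\Lambda_a+o(1))N^{m-2}\big)-e^{-N^m}.\tag{12}$$

**Upper bound.** Put $Y_i=\#(\mathcal P^-\cap Q_i)$. On $\mathcal G_i$ these points are $r$-separated, so $Y_i=O^*(1)$. By Lemmas 6 and 7,
$$0\le\mathbb EY_i-\mathbb P(E_i^-)\le\mathbb E[Y_i\mathbf 1_{\mathcal G_i^c}]+O^*(1)\,\mathbb P(\mathcal G_i\cap\{Y_i\ge2\})=O^*(\epsilon^8).\tag{13}$$
Therefore $\sum_i\mathbb P(E_i^-)=(\Lambda_a+o(1))N^{m-2}$. Lemma 6 also gives
$$\sum_i\sum_{j\sim i}\mathbb P(E_i^-\cap E_j^-)=N^m\,O^*(\epsilon^8)=o(N^{m-2}).$$
If $\mathcal A$ holds and $\mathcal B_a=\emptyset$, then no $E_i^-$ occurs, by Lemma 4(3). Hence
$$\mathbb P(\mathcal B_a=\emptyset)\le\exp\big(-(\Lambda_a+o(1))N^{m-2}\big)+e^{-N^m}.\tag{14}$$
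The terms $e^{-N^m}$ are negligible, so the first asymptotic formula follows.

**Symplectic zero sets.** Evaluation of $\mathcal H_N$ at each point is onto, so $f$ almost surely vanishes transversally, by Sard's theorem. Take $a=1$. If $\mathcal B_1=\emptyset$, the zero set is symplectic, so (12) is a lower bound for the probability of being symplectic. By Lemma 4(4), the proof of (14) gives the same upper bound for that probability. This proves the second formula.

**The constants.** Finiteness of $\Lambda_a$ is part of Lemma 7. If $\nu(x)=0$, then $\Omega_a=\{0\}$ and $\lambda_a(x)=0$. If $\nu(x)\ne0$, then $T_x\ne0$ by (5), so $b=T_x\cdot H\ne0$ almost surely. In that case $\Phi$ is a submersion at $0$, so $\Omega_a$ has interior and $\lambda_a(x)>0$. Thus $\Lambda_a>0$ exactly when $\nu\not\equiv0$.

The substitution $w\mapsto cw$ shows that $\Omega_a(H,cb)=c^2\,\Omega_a(H,b)$ for $c>0$. Together with (6), this gives $\lambda_a=c_a|\nu|^4$ when $m=2$.

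**The Poisson limit.** Let $m=2$ and fix a Borel set $U$. Apply (13) and both bounds of Lemma 8 to the events $\mathcal G_i\cap\{\mathcal P^-\cap Q_i\cap U\ne\emptyset\}$. Since all the $\mathcal G_i$ hold with probability tending to one,
$$\mathbb P(\mathcal P^-\cap U=\emptyset)\to\exp\Big(-\int_U\lambda_a\,dV\Big).$$
By Lemma 7, also $\mathbb E\,\#(\mathcal P^-\cap U)\to\int_U\lambda_a\,dV$. Kallenberg's criterion [Ka, Theorem 4.7] says that convergence of void probabilities and mean counts to those of a simple point process implies convergence in law. So $\mathcal P^-$ converges to the Poisson process of intensity $\lambda_a\,dV$.

Lemma 7 gives $\mathbb E\,\#(\mathcal P^+\setminus\mathcal P^-)\to0$, and Lemma 5 gives $\sum_i\mathbb P(\mathcal X_i)\to0$. So with probability tending to one, $\mathcal A$ holds, no $\mathcal X_i$ occurs, and $\mathcal P^+=\mathcal P^-$. By parts 2 and 3 of Lemma 4, the sets $\mathcal B_a$ and $\mathcal P^-$ are then both empty, or within Hausdorff distance $O^*(\epsilon^2)$ for the metric $g$. Hence $\mathcal B_a$ has the same limit. ∎

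## References

* [AG] M. Ancona, D. Gayet, *Metric and spectral aspects of random complex divisors*, arXiv:2311.09679.
* [Au] D. Auroux, *A remark about Donaldson's construction of symplectic submanifolds*, J. Symplectic Geom. 1 (2002).
* [AW] J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.
* [BG] L. Boutet de Monvel, V. Guillemin, *The Spectral Theory of Toeplitz Operators*, Ann. of Math. Studies 99, 1981.
* [BS] R. Boppana, J. Spencer, *A useful elementary correlation inequality*, J. Combin. Theory Ser. A 50 (1989).
* [BSZ] P. Bleher, B. Shiffman, S. Zelditch, *Universality and scaling of correlations between zeros on complex manifolds*, Invent. Math. 142 (2000).
* [Ch] L. Charles, *Quantization of compact symplectic manifolds*, arXiv:1409.8507.
* [DF] P. Diaconis, D. Freedman, *A dozen de Finetti-style results in search of a theory*, Ann. Inst. H. Poincaré Probab. Statist. 23 (1987).
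* [Do] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).
* [EL] P. Erdős, L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, in *Infinite and Finite Sets*, North-Holland, 1975.
* [FY] R. Feng, D. Yao, *Smallest distances between zeros of Gaussian analytic functions*, arXiv:2604.26316.
* [GU] V. Guillemin, A. Uribe, *The Laplace operator on the n-th tensor power of a line bundle: eigenvalues which are uniformly bounded in n*, Asymptotic Anal. 1 (1988).
* [Ka] O. Kallenberg, *Random Measures*, 3rd ed., Akademie-Verlag and Academic Press, 1983.
* [Ko] Yu. A. Kordyukov, *On asymptotic expansions of generalized Bergman kernels on symplectic manifolds*, arXiv:1703.04107.
* [MM] X. Ma, G. Marinescu, *Generalized Bergman kernels on symplectic manifolds*, Adv. Math. 217 (2008).
* [MV] S. Muirhead, H. Vanneuville, *The sharp phase transition for level set percolation of smooth planar Gaussian fields*, Ann. Inst. H. Poincaré Probab. Statist. 56 (2020).
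* [SZ1] B. Shiffman, S. Zelditch, *Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds*, J. Reine Angew. Math. 544 (2002); arXiv:math/0212180.
* [SZ2] B. Shiffman, S. Zelditch, *Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds: an addendum*, Proc. Amer. Math. Soc. 131 (2003), 291–302.
* [SZ3] B. Shiffman, S. Zelditch, *Random polynomials of high degree and Levy concentration of measure*, arXiv:math/0303335.
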